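\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,a4wide,enumitem}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Roman{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{setting}[thm]{Setting}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sO}{\mathcal O}
\newcommand{\sE}{\mathcal E}
\newcommand{\sL}{\mathcal L}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fm}{\mathfrak m}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathbb K}
\newcommand{\crys}{\mathrm{crys}}
\newcommand{\et}{\text{\'et}}
\newcommand{\rr}{\mathbf R}
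\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hl}{H}

\begin{document}
\title[Symmetric differentials and finite monodromy for isocrystals]{Symmetric differentials and finite monodromy\\ for isocrystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Brunebarbe, Klingler and Totaro, all local systems on a complex projective manifold without symmetric differentials have finite monodromy. We prove the same statement for arbitrary isocrystals on a smooth projective variety over $\overline{\F}_p$. We assume neither a Frobenius structure, nor convergence, nor a lifting of the variety. We also prove it for all $p$-adic local systems, and for all $\ell$-adic local systems with $\ell$ odd.
\end{abstract}
\maketitle

\section*{Introduction}

A projective variety with many local systems should carry many differential forms. Over the complex numbers, Esnault asked whether a smooth projective variety $X$ with infinite fundamental group has a non-zero \emph{symmetric differential}, that is, a non-zero section of $S^n\Omega^1_X$ for some $n\geq1$. Brunebarbe, Klingler and Totaro \cite{BKT13} showed that it does whenever the fundamental group has a linear representation with infinite image. Their proof is analytic. It uses harmonic maps, variations of Hodge structure and the curvature of period domains.

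In characteristic $p>0$ the place of complex local systems is taken by $\ell$-adic local systems and by isocrystals, and the same question can be asked for both. The results known so far make different hypotheses. Esnault and Mehta \cite{EM10} proved that stratified bundles on a simply connected smooth projective variety are trivial, and de~Jong conjectured that this holds for isocrystals too. Esnault and Shiho \cite{ES18} confirmed his conjecture for convergent isocrystals when $\mu_{\max}(\Omega^1_X)\leq0$. The same slope condition is used in \cite{Hyp26} to study $F$-isocrystals. It excludes all varieties of general type, whereas the absence of symmetric differentials does not.

Let $k=\overline{\F}_p$, let $W$ be its ring of Witt vectors and let $K=W[1/p]$. By an \emph{isocrystal} on a smooth $k$-scheme we mean a crystal of finite presentation over $W$, up to isogeny. Let $X$ be a smooth, projective and connected $k$-scheme, and let $x\in X(k)$. Isocrystals on $X$ form a neutral Tannakian category over $K$ \cite[\S1]{DTZ23}, whose Tannaka dual is denoted by $\pi_1^{\crys}(X/W,x)$. We consider the condition
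\begin{equation}\label{S}\tag{S}
\Hl^0(X,S^n\Omega^1_X)=0\quad\text{for all }n\geq1 .
\end{equation}
Our main result is the crystalline counterpart of the theorem of \cite{BKT13}.

\begin{mainthm}\label{main}
If $X$ satisfies \eqref{S}, then every isocrystal on $X$ becomes trivial on a finite \'etale cover. Equivalently, $\pi_1^{\crys}(X/W,x)$ is the profinite group $\pi_1^{\et}(X,x)$, seen as a group scheme over $K$.
\end{mainthm}

The proof passes through representations of the \'etale fundamental group, for which we obtain the following.

\begin{mainthm}\label{etale}
Assume that $X$ satisfies \eqref{S}. Let $E$ be a local field of characteristic $p$, or $\overline{\Q}_p$, or $\overline{\Q}_\ell$ with $\ell$ odd. Then every continuous representation $\pi_1^{\et}(X,x)\to\GL_r(E)$ has finite image.
\end{mainthm}

In both theorems the objects live on $X$ itself. They are not required to come from a model over a finite field. Here are two consequences of Theorem \ref{main}. The first is a case of de~Jong's conjecture.

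\begin{mainthm}\label{appl}
Assume that $X$ satisfies \eqref{S}.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $X$ is simply connected, then every isocrystal on $X$ is trivial.
\item Let $f\colon Z\to X$ be smooth and proper. Then $\rr^if_{\crys*}\sE$ has finite monodromy for every isocrystal $\sE$ on $Z$. Moreover the Newton polygon of $\Hl^i_{\crys}(Z_y/W)$ does not depend on $y\in X(k)$.
\end{enumerate}
\end{mainthm}

Let us explain where the symmetric differentials come from. Take an isocrystal defined over a finite field, with a lattice $L$. As in Dwork's theory of logarithmic growth \cite{Dwo73}, we look at the denominators that differential operators of order $j$ create in $L$. When a new denominator first appears, the leading term is a tensor. It is a symmetric differential of degree $j$, but it has values in a vector bundle, and the problem is to remove this bundle.

To do so we enlarge $L$ to the smallest lattices which are stable under the operators of level $0,1,2,\dots$. These lattices need not be locally free. However, their reductions descend along Frobenius to a bounded family of sheaves, and over a finite field such a family is finite. The resulting repetitions give Frobenius-linear equations, whose solutions are multivalued sections without poles. We evaluate the leading term on these sections and take a norm. This produces an ordinary symmetric differential. Under \eqref{S} the denominators are therefore bounded, and the isocrystal comes from a $p$-adic representation.

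The same argument works with coefficients in $\F_q((t))$, where it implies that $p$-adic representations cannot move. They are then arithmetic, and we conclude with Kedlaya's theorem on crystalline companions \cite{Ked26}. For $\ell\neq p$ we use instead Gaitsgory's theorem \cite{Gai07}, along with a lemma on periodic points of automorphisms of local rings. A deformation argument finally removes the assumption that the isocrystal is defined over a finite field.

The finiteness of bounded families is the reason for working over $\overline{\F}_p$, and we do not treat larger algebraically closed fields. The restriction to odd $\ell$ comes only from \cite{Gai07}. As in characteristic $0$, we do not know whether \eqref{S} forces the fundamental group itself to be finite.

The paper is organised as follows. In \S\ref{sec:chains} we construct multivalued sections from chains of Frobenius maps. In \S\ref{sec:lattices} we prove the existence of lattices stable under all differential operators, in mixed and in equal characteristic. In \S\ref{sec:reps} we deduce Theorem \ref{etale}, and in \S\ref{sec:isoc} we prove Theorems \ref{main} and \ref{appl}.

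\section*{Notation}

Throughout, $X$ is a smooth, projective and connected $k$-scheme of dimension $d$. We assume $d\geq2$, which is harmless because we can replace $X$ by $X\times\mathbb P^2$. A \emph{cover} is a connected finite \'etale cover. The symmetric power $S^n$ is the quotient of the $n$-th tensor power.

We fix a model $X_0$ of $X$ over $\F_q$, $q=p^a$, on which $x$ is rational, and we enlarge $q$ when needed. We write $F\colon X_0\to X_0$ for the $q$-Frobenius, and also for its base change to any $\F_q$-algebra. The group $\Pi=\pi_1^{\et}(X,x)$ is topologically finitely generated, and $F$ induces an automorphism $F_*$ of it. Slopes are taken with respect to a fixed ample class $h$ on $X_0$.

A \emph{stratified bundle} is a coherent sheaf $V$ with an action of the full ring of differential operators. It is locally free, and it is the same thing as a sequence of vector bundles $V_n$ with $V_0=V$ and isomorphisms $F^*V_{n+1}\simeq V_n$ \cite[Theorem 1.3]{Gie75}.

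\section{Multivalued sections and Frobenius chains}\label{sec:chains}

\subsection{Multivalued sections}
Fix an algebraic closure $\KK$ of $k(X)$. For a torsion free coherent sheaf $H$ on $X_0$ we denote by $H_\KK$ its fibre at $\Spec\KK$.

\begin{defn}
An element of $H_\KK$ is \emph{integral} if, for every point $y\in X_0$ of codimension one, its coordinates in a basis of $H_y$ are integral over $\sO_{X_0,y}$. We denote by $I(H)\subseteq H_\KK$ the $\KK$-span of the integral elements.
\end{defn}

Morphisms of sheaves and tensor products preserve integral elements.

\begin{lem}\label{norm}
Assume \eqref{S}. Then $I(S^n\Omega^1_{X_0})=0$ for all $n\geq1$. Every cover $Y$ of $X$ satisfies \eqref{S}, the group $\pi_1^{\et}(Y)^{\mathrm{ab}}$ is finite, and $\Hl^1_{\crys}(Y/W)\otimes K=0$.
\end{lem}
\begin{proof}
Let $s\neq0$ be integral. It is defined over an extension of $\F_q(X_0)$ of some finite degree $e$. Its norm, taken in the symmetric algebra, is a non-zero rational section of $S^{ne}\Omega^1_{X_0}$. This norm is a product of conjugates of $s$, so it is integral. Hence it is regular in codimension one, and so everywhere. This contradicts \eqref{S}.

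A section of $S^n\Omega^1_Y$ defines an integral element, so $Y$ satisfies \eqref{S}. In particular $\Hl^0(Y,\Omega^1_Y)=0$, and the Albanese variety of $Y$ is trivial by \cite{Igu55}. This gives the last two assertions.
\end{proof}

\subsection{Bounded families}
We use two results of Langer about torsion free sheaves of rank at most $r$ on $X_0$. First, there is a constant $c_0$ such that
\begin{equation}\label{langer}
\mu_{\max}(F^{n*}H)\leq q^n(\mu_{\max}(H)+c_0)
\end{equation}
for all $H$ and $n$ \cite[Corollary 2.5]{Lan04}. Second, the reflexive sheaves for which $c_1$ is numerically trivial, and for which $\mu_{\max}$ and $c_2\cdot h^{d-2}$ are bounded above, form a bounded family \cite[Theorem 4.4]{Lan04}.

\begin{lem}\label{finite}
Let $H_0,H_1,\dots$ be torsion free sheaves on $X_0$. Assume that $\mu_{\max}(H_n)$ is bounded above, and that the class of $F^{n*}H_n$ in $K_0(X_0)$ does not depend on $n$. Then the sheaves $H_n^{\vee\vee}$ fall into finitely many isomorphism classes.
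\end{lem}
\begin{proof}
We have $q^{ni}c_i(H_n)=c_i(H_0)$ for all $n$. Intersection numbers are integers, so all $c_i(H_n)$ with $i>0$ are numerically trivial. Passing to the double dual preserves $c_1$ and $\mu_{\max}$, and does not increase $c_2\cdot h^{d-2}$. So the $H_n^{\vee\vee}$ form a bounded family. They are given by $\F_q$-points of a Quot scheme of finite type, and there are finitely many such points.
\end{proof}

The following consequence is well known.

\begin{lem}\label{stratified}
A stratified bundle on $X_0$ becomes trivial, as a stratified bundle, on a cover of $X$.
\end{lem}
\begin{proof}
Let $(V_n)$ be the associated sequence. We have $\mu_{\max}(V_n)\leq q^{-n}\mu_{\max}(V_0)$, so by Lemma \ref{finite} the $V_n$ fall into finitely many classes. Hence there are arbitrarily large $m$ such that $F^{e*}V_m\simeq V_m$ for some $e>0$. Such a bundle is trivialised by a cover \cite[Satz 1.4]{LS77}, and then so are the $V_n$ with $n\leq m$. As there are finitely many classes, one cover $Y$ trivialises all the $V_n$. The maps $F^*\colon\Hl^0(Y,V_{n+1})\to\Hl^0(Y,V_n)$ are then bijective, if we enlarge $q$ so that $Y$ is defined over $\F_q$. Thus a basis of $\Hl^0(Y,V_0)$ trivialises the stratification.
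\end{proof}

\subsection{Frobenius chains}
The last step of the next proof is a semilinear form of Levitzki's theorem on semigroups of nilpotent matrices.

\begin{prop}\label{chain}
Let $H_0,H_1,\dots$ be torsion free sheaves on $X_0$ whose double duals fall into finitely many isomorphism classes. Suppose given maps $H_n\to F^*H_{n+1}$, so that the sheaves $M_n=F^{n*}H_n$ form a direct system. Let $N_n$ be the kernel of $M_{n,\KK}\to\varinjlim_m M_{m,\KK}$. Then
\[
M_{n,\KK}=I(M_n)+N_n\quad\text{for }n\gg0 .
\]
\end{prop}
\begin{proof}
We may assume that the $H_n$ are reflexive. Set $T_n=M_{n,\KK}/I(M_n)$. The space $\varinjlim M_{n,\KK}$ is finite dimensional, so it is enough to show that $T_\infty=\varinjlim T_n$ is zero.

Choose $n_1<n_2<\cdots$ and identifications of all $H_{n_i}$ with one sheaf $H$. Pullback is a semilinear bijection $F^{n*}\colon H_\KK\to(F^{n*}H)_\KK$. It raises coordinates to the power $q^n$, so it matches the integral elements on the two sides. We use it to identify every $T_{n_i}$ with $T=H_\KK/I(H)$. The transition maps become semilinear endomorphisms $t_{ij}$ of $T$, for $i<j$, with $t_{jl}t_{ij}=t_{il}$.

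We claim that each $t_{ij}$ is nilpotent. It is induced by $\tau=(F^{e*})^{-1}\circ u$, where $e=n_j-n_i$ and $u\colon H\to F^{e*}H$ is a map of sheaves. The space $H_\KK$ is the direct sum of a part on which $\tau$ is nilpotent and a part on which it is bijective. Since $\KK$ is algebraically closed, the second part is spanned by fixed vectors. In a basis of $H_y$, a fixed vector $(s_\alpha)$ satisfies
\[
s_\alpha^{q^e}=\sum_\beta u_{\alpha\beta}s_\beta,\qquad u_{\alpha\beta}\in\sO_{X_0,y}.
\]
For every absolute value of $\KK$ above $y$ we get $\max|s_\alpha|^{q^e}\leq\max|s_\alpha|$. So fixed vectors are integral, which proves the claim.

Suppose that $b=\dim T_\infty$ is positive. Passing to a subsequence, we may assume that every map $T_{n_i}\to T_\infty$ is surjective and that its kernel dies in $T_{n_{i+1}}$. Then all $t_{ij}$ have rank $b$. So $\bigwedge^bt_{ij}$ has rank one. Its kernel is a hyperplane $P_i$ which does not depend on $j$, and its image is a line $l_j$ which does not depend on $i$. We have $l_j\not\subseteq P_j$, because $\bigwedge^bt_{j-1,j+1}\neq0$. We have $l_j\subseteq P_i$ for $i<j$, because $t_{ij}$ is nilpotent. Hence the lines $l_2,l_3,\dots$ are linearly independent in the finite dimensional space $\bigwedge^bT$, which is absurd.
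\end{proof}

\section{Lattices stable under differential operators}\label{sec:lattices}

We treat two kinds of coefficients at the same time.

\begin{setting}\label{setting}
Let $\fo$ be a complete discrete valuation ring with uniformiser $\varpi$ and residue field $\F_q$. We are in one of the following cases.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The ring $\fo$ has characteristic $0$. We are given a $p$-torsion free crystal $L$ of finite presentation on $X_0/W(\F_q)$, with a $W(\F_q)$-linear action of $\fo$.
\item The ring $\fo$ is $\F_q[[\varpi]]$. We are given a $\varpi$-torsion free coherent sheaf $L$ on $X_0\otimes\fo$, and a stratification on $L[1/\varpi]$ relative to $\F_q((\varpi))$.
\end{enumerate}
We set $\sE=L[1/\varpi]$, and we denote its rank by $r\geq1$.
\end{setting}

A \emph{chart} is a non-empty affine open $U\subseteq X_0$ admitting \'etale coordinates $x_1,\dots,x_d$, together with a ring $A$. In case (a), $A$ is the base change to $\fo$ of a $p$-adically complete smooth lift of $\sO(U)$. In case (b), $A=\sO(U)[[\varpi]]$. Then $A$ is a regular domain and $\sE(A)$ is a projective $A[1/\varpi]$-module; for case (a) see \cite[\S1]{DTZ23}.

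The ring of differential operators $D=\bigoplus_\alpha A\partial^{[\alpha]}$ acts on $\sE(A)$. In case (a) we have $\partial^{[\alpha]}=\partial^\alpha/\alpha!$. We write $D_{\leq j}$ for the operators of order at most $j$, so that $D_{\leq j}/D_{\leq j-1}$ is dual to $S^j\Omega^1_A$. Let $D^{(m)}\subseteq D$ be the subring generated by $D_{\leq p^m}$. It is the image of Berthelot's ring of level $m$ \cite[\S2.2]{Ber96}. It is generated over $A$ by the $\partial_i^{[p^j]}$ with $j\leq m$, and it is spanned by the operators $\prod_i\lfloor\alpha_i/p^m\rfloor!\cdot\partial^{[\alpha]}$.

\begin{defn}
A \emph{lattice} in $\sE$ is a subobject $\Lambda$ whose values on charts are reflexive, and such that $\varpi^NL\subseteq\Lambda\subseteq\varpi^{-N}L$ for some $N$. Here subobject means subcrystal stable under $\fo$ in case (a), and coherent subsheaf in case (b).
\end{defn}

Reflexivity means that $\Lambda(A)=\sE(A)\cap\Lambda(A)_{(\varpi)}$. Equivalently, the coherent sheaf $\Lambda/\varpi$ on $X_0$ is torsion free. So inclusions between lattices can be tested over the discrete valuation ring $A_{(\varpi)}$ of a single chart. We replace $L$ by its double dual, so that $L$ is a lattice.

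\begin{rmk}\label{gluing}
In case (a), two charts with the same $U$ are related by an isomorphism lifting the identity. The crystal gives a compatible isomorphism between its values. This isomorphism respects the actions of $D$ and is the identity modulo $p$. Therefore a local construction which does not depend on coordinates is global. It gives a crystal if it produces a submodule stable under the connection, and it gives a map of sheaves on $X_0$ if it produces a linear map modulo $p$.
\end{rmk}

Our aim is the following theorem.

\begin{thm}\label{stable}
In the situation of Setting \ref{setting}, assume \eqref{S}. Then $\sE$ has a lattice which is stable under $D$.
\end{thm}

We assume \eqref{S} until the end of this section.

\subsection{Operators of finite level}
In case (a) the next proposition says that $\sE$ is convergent. The reading of leading terms of differential operators as differential forms is borrowed from the local theory of refined radii \cite{Xia12}.

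\begin{prop}\label{level}
For every $m\geq0$, $\sE$ has a lattice stable under $D^{(m)}$.
\end{prop}
\begin{proof}
In case (b) the $A$-module $D^{(m)}$ is finitely generated, and we take the double dual of $D^{(m)}L$.

In case (a) the lattice $L$ works for $m=0$, and we argue by induction. Let $m\geq1$. We allow lattices in $\sE\otimes\fo'$, where $\fo'=\fo[\varpi^{1/N}]$ for some $N$. For $t\in\frac1N\Z_{\geq0}$, say that such a lattice has \emph{type} $t$ if it is stable under $D^{(m-1)}$ and under $\varpi^tD_{\leq p^m}$. By induction there is a lattice of type $t$ for some $t$.

Let $\Lambda$ have type $t>0$, and set $\delta=\min(t,1)$. We construct a lattice of type $t-\delta/r$. The sheaf $\Lambda/\varpi^\delta$ on $X_0\otimes\fo'/\varpi^\delta$ has no embedded points, and it is locally free outside a subset of codimension two. For $P\in D_{\leq p^m}$, the operator $\varpi^tP$ acts on this sheaf, and it acts by zero if $P\in D^{(m-1)}$. So this action is linear and depends only on the symbol of $P$. Every $\partial^{[\alpha]}$ with all $\alpha_i<p^m$ lies in $D^{(m-1)}$. We therefore obtain a global section
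\[
\theta=\sum_i\theta_i\otimes(dx_i)^{p^m}\quad\text{of}\quad\mathcal End(\Lambda/\varpi^\delta)\otimes S^{p^m}\Omega^1_{X_0},\qquad\text{where }\theta_i=\varpi^t\partial_i^{[p^m]}.
\]
The non-leading coefficients of the characteristic polynomial of $\theta$ are symmetric differentials with coefficients in $\fo'/\varpi^\delta$, defined outside codimension two. They vanish by \eqref{S}. By Cayley--Hamilton $\theta^r=0$, and so $\theta_i^r\Lambda\subseteq\varpi^\delta\Lambda$.

Enlarge $N$ and put $\theta'_i=\varpi^{-\delta/r}\theta_i$. Every monomial in the $\theta'_i$ maps $\Lambda$ into $\varpi^{-d\delta}\Lambda$. Let $D'$ be the ring generated by $D^{(m-1)}$ and $\varpi^{t-\delta/r}D_{\leq p^m}$. By the Leibniz rule, $D'$ is spanned over the functions by monomials in the commuting operators $\theta'_i$ and $\partial_i^{[p^j]}$, $j<m$. Hence $D'\Lambda\subseteq\varpi^{-d\delta}\Lambda$. The double dual of $D'\Lambda$ has type $t-\delta/r$.

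Repeating this, we reach a lattice $\Lambda$ of type $t\leq1/(r+1)$. The subobjects $\Lambda^s=\sE\cap\varpi^s\Lambda$ are lattices in $\sE$, and $D_{\leq p^m}\Lambda^{s+t}\subseteq\Lambda^s$. Consider the chain
\[
\Lambda^0\supseteq\Lambda^t\supseteq\dots\supseteq\Lambda^{(r+1)t}\supseteq\varpi\Lambda^0 .
\]
Since $\Lambda^0/\varpi$ has rank $r$, we have $\Lambda^{jt}=\Lambda^{(j+1)t}$ for some $j$. This lattice is stable under $D^{(m)}$.
\end{proof}

Recall that $q=p^a$. By Proposition \ref{level} there is a smallest $D^{(an)}$-stable lattice $\Lambda_n$ containing $L$, namely the double dual of $D^{(an)}L$. These lattices increase with $n$. Set $M_n=\Lambda_n/\varpi$.

By Frobenius descent \cite[Th\'eor\`eme 2.3.6]{Ber00}, $F^{n*}$ is an equivalence from modules with integrable connection on $X_0$ to modules over Berthelot's ring of level $an$. Thus $M_n=F^{n*}H_n$ for a torsion free sheaf $H_n$ with an integrable connection. Moreover the map $M_n\to M_{n+1}$ descends to a map $H_n\to F^*H_{n+1}$.

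\begin{lem}\label{bounded}
The sheaves $H_n^{\vee\vee}$ fall into finitely many isomorphism classes.
\end{lem}
\begin{proof}
We check the hypotheses of Lemma \ref{finite}. The quotient $\Lambda_n/L$ has a finite filtration with graded pieces killed by $\varpi$. So the kernel and the cokernel of $\varpi$ on it have the same class in $K_0(X_0)$. The snake lemma gives $[M_n]=[L/\varpi]$. In particular $q^n\deg H_n$ is independent of $n$, so $\deg H_n=0$. It remains to bound $\mu_{\min}(H_n)$ from below.

Let $Q\neq0$ be a torsion free quotient of $H_n$ by a horizontal subsheaf. The kernel of $\Lambda_n\to F^{n*}Q$ is a $D^{(an)}$-stable lattice, strictly smaller than $\Lambda_n$. So it does not contain $L$, and the map $L/\varpi\to F^{n*}Q$ is non-zero. By \eqref{langer},
\[
\mu_{\max}(Q)\geq q^{-n}\mu_{\min}(L/\varpi)-c_0\geq-c_1 ,
\]
where $c_1$ does not depend on $n$ or $Q$.

Embed $\Omega^1_{X_0}$ in a direct sum of copies of a line bundle of degree $c_2\geq0$. Suppose that two consecutive Harder--Narasimhan slopes of $H_n$ differ by more than $c_2$. Then the corresponding step $H'$ is horizontal, because the linear map $H'\to(H_n/H')\otimes\Omega^1_{X_0}$ must vanish. Let $Q$ be the quotient by the last such step, or $Q=H_n$ if there is none. Then $\mu_{\min}(H_n)=\mu_{\min}(Q)\geq-c_1-rc_2$.
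\end{proof}

\subsection{Growth of denominators}
Let $G(j)$ be the least integer $g$ such that $\varpi^gD_{\leq j}L\subseteq L$. This is a non-decreasing function of $j$, and it does not depend on the chart.

\begin{lem}\label{plateau}
For every $c\geq1$ there are arbitrarily large $j$ such that $G(j+c)=G(j)$.
\end{lem}
\begin{proof}
Consider case (a), and let $e$ be the valuation of $p$ in $\fo$. By Proposition \ref{level} there is a constant $C_m$ with $\varpi^{C_m}D^{(m)}L\subseteq L$. The description of $D^{(m)}$ gives $G(j)\leq C_m+ej/p^m$. This holds for every $m$, so $G(j)/j$ tends to $0$. As $G$ takes integer values, the lemma follows.

In case (b) we use the argument behind the $p$-adic criterion for order sequences \cite{SV86}. Let $B$ be the localisation of $A[z_1,\dots,z_d]$ at the prime $(\varpi)$, and set $L_B=L(A)\otimes B$. The operators $\delta_i=\sum_{|\alpha|=i}z^\alpha\partial^{[\alpha]}$ act on $B$ and on $L_B[1/\varpi]$. They satisfy
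\[
\delta_i\delta_j=\binom{i+j}{i}\delta_{i+j},\qquad\delta_j(fv)=\sum_i\delta_i(f)\,\delta_{j-i}(v).
\]
Put $L_j=\sum_{i\leq j}B\,\delta_iL_B$ and $L_{-1}=0$. Comparing coefficients of the monomials $z^\alpha$, we see that $G(j)$ is the least $g$ with $\varpi^gL_j\subseteq L_B$.

Fix $m\geq r$ and set $J=L_{p^m-1}$. Since we are in characteristic $p$, the module $J$ is stable under $\delta_i$ for $i<p^m$. Call $j\in[0,p^m-1]$ a \emph{jump} if $L_j\not\subseteq L_{j-1}+\varpi J$. As $J/\varpi J$ has dimension $r$, there are at most $r$ jumps.

If $j$ is a jump and $p\nmid\binom ji$, then $i$ is a jump. Otherwise, applying $\delta_{j-i}$ to the inclusion $\delta_iL_B\subseteq L_{i-1}+\varpi J$ would give $\delta_jL_B\subseteq L_{j-1}+\varpi J$. By Lucas' theorem, a jump with $s$ non-zero digits in base $p$ thus gives at least $2^s$ jumps, so $s<r$. In particular the last jump $j_0$ is smaller than $p^m-p^{m-r}$. By Nakayama's lemma $L_{j_0}=J$. Hence $G$ is constant on the interval $[p^m-p^{m-r},p^m-1]$. Now let $m$ grow.
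\end{proof}

\subsection{The leading term}

\begin{proof}[Proof of Theorem \ref{stable}]
If $G$ is bounded, then the double dual of $DL$ is the required lattice. Assume that $G$ is unbounded.

Applying the above construction to the lattice $L^\vee$ of $\sE^\vee$, we get lattices $\Lambda'_n\supseteq L^\vee$ and sheaves $M'_n=\Lambda'_n/\varpi$. By Lemma \ref{bounded} and Proposition \ref{chain} we can fix $n$, and then $m>n$, with the following property:
\begin{equation}\label{span}
\begin{split}
M_{n,\KK}&=I(M_n)+\ker(M_n\to M_m)_\KK,\\
M'_{n,\KK}&=I(M'_n)+\ker(M'_n\to M'_m)_\KK .
\end{split}
\end{equation}

For $i\geq0$ let $G_i(j)$ be the least integer $g$ such that $\varpi^g\langle D_{\leq j}\Lambda_i,\Lambda'_i\rangle\subseteq A$. This condition can be tested in $A_{(\varpi)}$. Choose $c$ such that $\Lambda_m$ and $\Lambda'_m$ are spanned over $A_{(\varpi)}$ by elements of $D_{\leq c}L$ and $D_{\leq c}L^\vee$. The identity
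\[
\langle v,\partial^{[\beta]}w\rangle=\sum_{\gamma\leq\beta}(-1)^{|\gamma|}\,\partial^{[\beta-\gamma]}\langle\partial^{[\gamma]}v,w\rangle
\]
gives the last of the inequalities
\[
G(j)\leq G_n(j)\leq G_m(j)\leq G(j+2c).
\]
By Lemma \ref{plateau} there is $j_0$ such that $g:=G(j_0)=G(j_0+2c)$ is larger than $G_n(0)$. Then $G_n(j_0)=G_m(j_0)=g$. Let $j\leq j_0$ be the least integer with $G_n(j)=g$. We have $j\geq1$.

For $v\in\Lambda_n$, $w\in\Lambda'_n$ and $P\in D_{\leq j}$, consider the class of $\varpi^g\langle Pv,w\rangle$ in $A/\varpi$. It vanishes if $P\in D_{\leq j-1}$, by the choice of $j$. So it depends only on the symbol of $P$, and it is $A$-linear in $v$ and in $w$. By Remark \ref{gluing} we obtain a map of sheaves on $X_0$,
\[
\omega\colon M_n\otimes M'_n\longrightarrow S^j\Omega^1_{X_0},\qquad v\otimes w\longmapsto\sum_{|\alpha|=j}\varpi^g\langle\partial^{[\alpha]}v,w\rangle\,dx^\alpha \bmod\varpi .
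\]
It is non-zero because $G_n(j)=g$.

If $v\in\Lambda_n\cap\varpi\Lambda_m$, then $\omega(v\otimes w)=0$, because $G_m(j)\leq g$. The same holds if $w\in\Lambda'_n\cap\varpi\Lambda'_m$. So $\omega$ kills both kernels in \eqref{span}, and it must be non-zero on $I(M_n)\otimes I(M'_n)$. Therefore $I(S^j\Omega^1_{X_0})\neq0$. This contradicts Lemma \ref{norm}.
\end{proof}

\section{Representations of the \'etale fundamental group}\label{sec:reps}

In this section we assume \eqref{S} and prove Theorem \ref{etale}. By Lemma \ref{norm} we are free to replace $X$ by a cover.

\subsection{Coefficients of characteristic $p$}
As in \cite{EM10}, we let Frobenius act on a moduli space of vector bundles. Theorem \ref{stable} will show that this action has no points of indeterminacy on the subvarieties that we meet.

\begin{prop}\label{charp}
A continuous representation $\rho$ of $\Pi$ over a local field of characteristic $p$ has finite image.
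\end{prop}
\begin{proof}
After passing to a cover and enlarging $q$, we may assume that $\rho$ has values in $\mathrm{SL}_r(\F_q[[t]])$ and is trivial modulo $t$. It is enough to show that such a $\rho$ has a non-zero invariant vector if $r>0$. Indeed $\rho$ is then unipotent by induction, and a finitely generated unipotent group in characteristic $p$ is finite. So suppose that $\rho$ has no invariants.

\emph{Step 1: a stratified bundle over a finitely generated field.}
Tensor the local systems $\rho\circ F_*^{-n}\bmod t^i$ with $\sO_X$ over $\F_q$. By Grothendieck's existence theorem, the resulting bundles come from a vector bundle on $X_0\otimes k[[t]]$, which is trivial modulo $t$. Let $V_n$ be its generic fibre. Then $F^*V_{n+1}\simeq V_n$.

The bundle $V_0$ has a model $V'_0$ over a subfield $k'\subseteq k((t))$ which is finitely generated over $\F_q$. By semicontinuity and \eqref{S}, we have $\Hl^0(\mathcal End(V_0)\otimes\Omega^1)=0$. So the Cartier connection is the only connection on $V_0$. Finding a connection is an affine-linear problem, so this one is defined over $k'$. Its $p$-curvature is zero, and $V'_0$ descends along the relative $p$-Frobenius over $k'$. The descended bundle is again a model of a generic fibre whose special fibre is trivial, so the argument can be repeated. We get models $V'_n$ of $V_n$ over $k'$, with $F^*V'_{n+1}\simeq V'_n$.

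\emph{Step 2: moduli points.}
Enlarging $q$, choose a smooth complete intersection curve $C\subseteq X_0$ of genus at least $2$. Its geometric fundamental group maps onto $\Pi$. Let $\mathcal M$ be the projective moduli space of semistable bundles of rank $r$ and trivial determinant on $C$. The bundles whose pullback by $F$ is semistable form an open subset $\mathcal M^\circ$, and pullback defines a morphism $\phi\colon\mathcal M^\circ\to\mathcal M$.

The bundle $V'_n|_C$ is semistable, since it specialises to the trivial bundle. It gives a point $b_n\in\mathcal M(k')$, and $\phi(b_{n+1})=b_n$. Let $B_n\subseteq\mathcal M$ be the closure of the image of $b_n$.

We claim that $\dim B_0>0$. Otherwise $b_0$ equals its specialisation at $t=0$, which is the class of the trivial bundle. Then $V_0|_C$ has a non-zero section. But its space of sections is
\[
\Big(\varprojlim_i(\rho\bmod t^i)^\Pi\otimes_{\F_q}k\Big)[1/t].
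\]
This is zero, because the finite groups $(\rho\bmod t^i)^\Pi$ have inverse limit zero and so form a pro-zero system. This proves the claim.

The function fields of the $B_n$ form an increasing chain of subfields of $k'$. Since $k'$ is finitely generated, this chain is stationary. So for $n\gg0$ the $B_n$ have the same dimension $e>0$, and $\phi\colon B_{n+1}\dashrightarrow B_n$ is birational.

\emph{Step 3: $B_n$ is contained in $\mathcal M^\circ$.}
Let $b\in B_n$ be a closed point. Choose a projective model $B'$ of $k'$ with a morphism to $B_n$, and a closed point $b'$ above $b$. Choose a curve through $b'$ which meets the smooth locus of $B'$. A branch of this curve gives a point of the smooth locus, with values in a field $\F_{q'}((\varpi))$, which specialises to $b'$. By the implicit function theorem we can move this point slightly, so that its \'etale coordinates become algebraically independent over $\F_q$. This gives an embedding $k'\subseteq\F_{q'}((\varpi))$ under which $b_n$ specialises to $b$.

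By case (b) of Theorem \ref{stable}, the stratified bundle $V'_0\otimes\F_{q'}((\varpi))$ has a $D$-stable lattice $\Lambda$. The sheaf $\Lambda/\varpi$ is a stratified bundle, so $\Lambda$ is locally free. By Cartier descent $\Lambda$ is the pullback by $F^n$ of a vector bundle on $X_0\otimes\F_{q'}[[\varpi]]$. The generic fibre of this bundle is $V'_n\otimes\F_{q'}((\varpi))$, and its special fibre is stratified. By Lemma \ref{stratified} the special fibre is trivialised by a cover. Hence its restriction to $C$ is semistable and remains so after pullback by $F$. This restriction represents $b$, so $b\in\mathcal M^\circ$.

\emph{Step 4: degrees.}
Let $\Theta$ be an ample determinant line bundle on $\mathcal M$ \cite{Fal93}. By semistable reduction, every complete curve in $\mathcal M_k$ is dominated by a smooth projective curve $\Gamma$ carrying a family $\mathcal V$ of semistable bundles on $C\times\Gamma$. By Riemann--Roch, the degree of $\Theta$ on $\Gamma$ is a fixed positive multiple of $c_2(\mathcal V)$. Pullback by $F\times\mathrm{id}_\Gamma$ multiplies $c_2(\mathcal V)$ by $q$. So by Step 3, $\phi$ is a morphism on $B_{n+1}$, and $\phi^*\Theta$ is numerically equivalent to $q\Theta$ there. For $n\gg0$ we get
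\[
(\Theta^e\cdot B_n)=q^e\,(\Theta^e\cdot B_{n+1}).
\]
This is impossible for an infinite sequence of positive integers.
\end{proof}

\subsection{Arithmetic representations}

\begin{lem}\label{newton}
Every convergent $F$-isocrystal on $X_0$ with coefficients in $\overline{\Q}_p$ has constant Newton polygon.
\end{lem}
\begin{proof}
After enlarging $q$, such an object is given by $\sE$ as in Setting \ref{setting}(a) and an $\fo$-linear isomorphism $\Phi\colon F^*\sE\to\sE$. Let $\Lambda$ be a $D$-stable lattice. It is locally free, and $F^{n*}\Lambda$ is $D$-stable as well. Choose $N$ such that $\varpi^N\Phi^n$ maps $F^{n*}\Lambda$ into $\Lambda$. The graded pieces of the $\varpi$-adic filtration of the cokernel are stratified, hence locally free. So $\Phi^n$ has the same elementary divisors at all points. The Newton polygon at a point is the limit of the corresponding normalised Hodge polygons \cite[\S1.4]{Kat79}. It is therefore constant.
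\end{proof}

Call a continuous semisimple representation of $\Pi$ \emph{arithmetic} if its isomorphism class is fixed by a power of $F_*$. Its irreducible constituents are then arithmetic too.

\begin{rmk}\label{extend}
Let $\rho$ be an absolutely irreducible arithmetic representation over a local field. After enlarging $q$ and the coefficient field, it extends to a continuous representation of $\pi_1^{\et}(X_0,x)=\Pi\rtimes\widehat{\Z}$ with determinant of finite order. Indeed, choose an intertwiner for Frobenius with determinant $1$. Conjugation by it preserves the lattice spanned by $\rho(\Pi)$ in the matrix algebra, so it generates a relatively compact group. Moreover $\det\rho$ has finite order by Lemma \ref{norm}.
\end{rmk}

We need Deligne's conjecture on companions, which is now a theorem of Lafforgue, Deligne, Drinfeld, Abe, Abe--Esnault and Kedlaya. We use the following part of \cite[Theorem 0.1.1]{Ked26}. Consider an irreducible lisse $\overline{\Q}_\ell$-sheaf or $F$-isocrystal on $X_0$, with determinant of finite order. Its Frobenius polynomials at closed points have coefficients in one number field. Their roots have absolute value $1$ at every place, finite or infinite, which does not lie above $p$. For every place above $p$ there is an irreducible $F$-isocrystal on $X_0$, with determinant of finite order, which has the same Frobenius polynomials.

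\begin{prop}\label{arithmetic}
Let $\ell$ be any prime, possibly equal to $p$. An arithmetic representation $\rho\colon\Pi\to\GL_r(\overline{\Q}_\ell)$ has finite image.
\end{prop}
\begin{proof}
We may assume that $\rho$ is irreducible, and we extend it as in Remark \ref{extend}. If $\ell=p$, we regard it as a unit-root $F$-isocrystal \cite{Cre87}. By Lemma \ref{newton} each crystalline companion has constant Newton polygon, so it has a slope filtration \cite[Corollary 4.2]{Ked22}. Being irreducible, it has a single slope. This slope is zero, because the determinant has finite order.

We finish as in \cite{Kos17}. The Frobenius eigenvalues have absolute value $1$ at all places and have bounded degree. So they lie in a finite set of roots of unity. By Chebotarev's theorem the trace of $\rho$ takes finitely many values. By Burnside's theorem the image of $\rho$ is finite.
\end{proof}

\subsection{Periodic points}
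To find arithmetic representations we look for fixed points of Frobenius on a deformation space, following de~Jong \cite{dJ01} and Drinfeld \cite{Dri01}; see also \cite{EK22}. On a smooth deformation space such points exist by a count of equations. The next lemma does not need smoothness. For a ring automorphism $\tau$, let $I_\tau$ be the ideal generated by all the elements $\tau(f)-f$.

\begin{lem}\label{periodic}
Let $R$ be a complete Noetherian local domain of characteristic $0$, with residue field $\F_\ell$ and of dimension $n+1\geq2$. Let $\sigma$ be an automorphism of $R$ such that $R/(\ell,I_{\sigma^m})$ is finite for all $m\geq1$. Then infinitely many closed points of $\Spec R[1/\ell]$ are periodic under $\sigma$.
\end{lem}
\begin{proof}
Suppose that there are only finitely many. We replace $\sigma$ by a power so that all of them contain $I_\sigma$, and so that no root of unity other than $1$ is an eigenvalue of $\sigma$ on their cotangent spaces.

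We first show, as in \cite{SS74}, that $I_{\sigma^m}[1/\ell]=I_\sigma[1/\ell]$ for all $m\geq1$. This only has to be checked at a periodic maximal ideal $\mathfrak n$. The derivation $f\mapsto\sigma(f)-f$ induces a $\sigma$-equivariant surjection $\mathfrak n/\mathfrak n^2\to(I_\sigma)_{\mathfrak n}/\mathfrak n(I_\sigma)_{\mathfrak n}$. So $1+\sigma+\dots+\sigma^{m-1}$ is invertible on the target. The elements $\sigma^m(f)-f$ therefore generate the target, and Nakayama's lemma gives the equality.

Since $R/\ell$ is infinite, there is a non-zero $f\in I_\sigma$. It lies in $I_\tau[1/\ell]$ for every power $\tau=\sigma^m$ with $m\geq1$. Moreover, for every $N$ one of these powers satisfies $I_\tau\subseteq\fm^N$, because $R/\fm^N$ is finite.

Let $\kappa$ be an uncountable algebraically closed field of characteristic $\ell$. We replace $R$ by the quotient of $R\,\widehat\otimes\,W(\kappa)$ by a minimal prime, chosen so that the dimension is still $n+1$. We replace $\sigma$ by a power fixing this prime. The new ring contains the old one. The properties in the last paragraph still hold, and the rings $R/(\ell,I_\tau)$ are Artinian.

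Take $y_1,\dots,y_n$ to be very general $W(\kappa)$-linear combinations of generators of $\fm$. We can arrange that
\[
(\ell,y_1,\dots,y_n)\quad\text{and}\quad(\ell,\tau y_1-y_1,\dots,\tau y_n-y_n)
\]
are systems of parameters for all powers $\tau$, since these are countably many dense open conditions over $\kappa$. Then $R$ is finite and generically \'etale over $P=W(\kappa)[[y_1,\dots,y_n]]$. Clearing denominators in the diagonal idempotent, we find $\sum u_i\otimes v_i\in R\otimes_PR$ which kills the diagonal ideal and satisfies $\Delta:=\sum u_iv_i\neq0$.

Fix $\tau$. Set $\mathfrak a=(\tau y_1-y_1,\dots,\tau y_n-y_n)\subseteq I_\tau$ and $\Delta_\tau=\sum u_i\tau(v_i)$. The rule $u\otimes v\mapsto u\tau(v)$ defines a ring map $R\otimes_PR\to R/\mathfrak a$. It follows that $\Delta_\tau I_\tau\subseteq\mathfrak a$, and so $\ell^ef\Delta_\tau\in\mathfrak a$ for some $e\geq1$.

There is a non-zero $c\in R$ which kills $((z_1,\dots,z_n):z_{n+1})/(z_1,\dots,z_n)$ for every system of parameters $z_1,\dots,z_{n+1}$ \cite[Theorem 8.1.1 and Corollary 8.1.4]{BH93}. Hence $cf\Delta_\tau\in\mathfrak a$. As $\Delta_\tau\equiv\Delta$ modulo $I_\tau$, we get $cf\Delta\in I_\tau$. The element $cf\Delta$ is non-zero and does not depend on $\tau$. But it lies in every $\fm^N$, which is absurd.
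\end{proof}

\subsection{Coefficients of characteristic zero}
Theorem \ref{etale} follows from Proposition \ref{charp} and the next result. We allow finite extensions of $K$ because they are needed in \S\ref{sec:isoc}.

\begin{thm}\label{charzero}
Let $E$ be a finite extension of $\Q_p$, of $K$, or of $\Q_\ell$ with $\ell$ odd. Every continuous representation $\rho\colon\Pi\to\GL_r(E)$ has finite image.
\end{thm}
\begin{proof}
Let $\ell$ be the residue characteristic of $E$. After passing to a cover, we may assume that $\rho$ is integral and residually trivial. Let $R$ be the universal deformation ring of the trivial $r$-dimensional determinant of $\Pi$ over $\F_\ell$, in the sense of \cite{Che14}. We use the following facts from \cite[\S\S2--3]{Che14}; for continuity see also \cite[\S4]{BHKT19}. The ring $R$ is a complete Noetherian local $\Z_\ell$-algebra. It is topologically generated by the coefficients of the characteristic polynomials of the elements of $\Pi$. A continuous map from $R$ to a local field corresponds to a continuous semisimple representation over a finite extension of that field. Finally, $F_*$ induces an automorphism $\sigma$ of $R$.

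We claim that $R[1/\ell]$ has dimension zero. Observe first that an infinite quotient of $R/\ell$ has a continuous map with infinite image to a local field of characteristic $\ell$. The corresponding representation has infinite image, since otherwise its characteristic polynomials would have coefficients in a finite field.

If $\ell=p$, Proposition \ref{charp} now shows that $R/p$ is finite, and the claim follows.

Let $\ell\neq p$ be odd. Gaitsgory's theorem \cite{Gai07}, conjectured in \cite{dJ01}, states that a continuous representation of $\pi_1^{\et}(X_0,x)$ over a local field of characteristic $\ell$ has finite image on $\Pi$. (It is enough to know this for a complete intersection curve in $X_0$.) By Remark \ref{extend}, arithmetic representations over such fields have finite image. So $R/(\ell,I_{\sigma^m})$ is finite for all $m$. If the claim fails, we apply Lemma \ref{periodic} to an irreducible component of $\Spec R$ and a power of $\sigma$. We find infinitely many arithmetic representations of dimension $r$ over $\overline{\Q}_\ell$. They have finite image by Proposition \ref{arithmetic}.

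On the other hand, by Jordan's theorem each of them is abelian on an open subgroup of bounded index. There are finitely many such subgroups, and their abelianisations are finite by Lemma \ref{norm}. So these representations all factor through one finite group. This contradiction proves the claim.

By the claim, $\Spec R[1/\ell]$ is a finite set, so all its points are arithmetic. They have finite image by Proposition \ref{arithmetic}. The characteristic polynomials of $\rho$ define one of these points. Hence $\rho$ is unipotent on an open subgroup of $\Pi$. This subgroup has finite abelianisation and $E$ has characteristic $0$, so $\rho$ is trivial on it.
\end{proof}

\section{The monodromy of isocrystals}\label{sec:isoc}

We keep assuming \eqref{S}, and we prove Theorems \ref{main} and \ref{appl}.

\subsection{The case of a finite field of definition}

\begin{prop}\label{finitefield}
Let $\sE$ be as in Setting \ref{setting}\textup{(a)}. Then the pullback of $\sE$ to some cover of $X$ is trivial.
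\end{prop}
\begin{proof}
Let $\Lambda$ be a $D$-stable lattice, which exists by Theorem \ref{stable}. It is locally free. Call a section of a $D$-module \emph{flat} if it is killed by all $\partial^{[\alpha]}$ with $\alpha\neq0$. We show by induction on $n$ that $\Lambda/\varpi^n$ has a basis of flat sections on a cover $Y_n$ of $X$. For $n=1$ this is Lemma \ref{stratified}.

Let $s$ be a member of such a basis on $Y_n$. Both $Y_n$ and $s$ are defined over a finite field. On a chart $A$ of $Y_n$ consider the $D$-module
\[
J=\{(v,f)\in\Lambda/\varpi^{n+1}\oplus A\ :\ v\equiv fs\bmod\varpi^n\}.
\]
It is an extension of $A$ by $\varpi^n\Lambda/\varpi^{n+1}\Lambda\simeq\Lambda/\varpi$. So the modules $J/\varpi J$ glue to a stratified bundle, which is an extension of $\sO_{Y_n}$ by $\Lambda/\varpi$. By Lemma \ref{stratified}, on a further cover the section $1$ lifts to a flat section of $J/\varpi J$. This lift has a unique representative of the form $(v,1)$. Since $\varpi J$ meets $\Lambda/\varpi$ trivially, $v$ is a flat section lifting $s$. This completes the induction.

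Put $\breve\fo=\fo\otimes_{W(\F_q)}W$. We may take the $Y_n$ to be a tower of Galois covers. The flat sections of $\Lambda/\varpi^n$ on $Y_n$ form a free $\breve\fo/\varpi^n$-module of rank $r$. The Galois actions on these modules give a continuous representation $\rho\colon\Pi\to\GL_r(\breve\fo)$. It has finite image by Theorem \ref{charzero}. On the cover defined by its kernel, the crystals $\Lambda/\varpi^n$ have compatible bases of flat sections. So $\Lambda$ is trivial there.
\end{proof}

\subsection{The general case}

\begin{proof}[Proof of Theorem \ref{main}]
Write the given isocrystal as $\sE=L[1/p]$, where $L$ is a $p$-torsion free crystal on $X/W$. Let $r$ be its rank. After enlarging $q$, the module with connection $L/p$ has a model $\overline L$ on $X_0$.

We consider deformations of $\overline L$ to finite local $W(\F_q)$-algebras $B$ with residue field $\F_q$. A deformation is a crystal on $X_0$ with an action of $B$, whose values on charts are flat over $B$, together with an identification of its reduction with $\overline L$. On charts these are modules with connection which are flat over $B$. So Schlessinger's conditions hold, just as for coherent sheaves. The tangent space is the space of self-extensions of $\overline L$ as a module with integrable connection. It is finite dimensional, because $\mathrm{Ext}^1_{\sO}(\overline L,\overline L)$ and $\mathrm{Hom}_{\sO}(\overline L,\overline L\otimes\Omega^1_{X_0})$ are. Hence there is a versal formal deformation $(\sL_n)$ over a complete Noetherian local ring $(R,\fm)$, where $\sL_n$ is defined over $R/\fm^n$ \cite{Sch68}.

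We claim that $L$ is obtained from it through a map $\psi\colon R\to W$. Let $B_n\subseteq W/p^n$ be the preimage of $\F_q$. The preimage of $\overline L$ in $L/p^n$ is flat over $B_n$, and it gives back $L/p^n$ by extension of scalars. Each map $B_{n+1}\to B_n$ is a filtered union of surjections of finite local rings with residue field $\F_q$. So versality gives compatible maps $R\to B_n$ inducing these deformations, and $\psi$ is their limit.

Choose a maximal ideal of $R[1/p]$ containing $\ker\psi$. Its residue field is finite over $\Q_p$, so it gives a map $z\colon R\to\fo$ to the ring of integers of a $p$-adic field. Let $\sE_z$ be the isocrystal obtained from $(\sL_n)$ through $z$. It has rank $r$, and over the residue field of $\fo$ it is an object of Setting \ref{setting}(a). By Proposition \ref{finitefield} there is a finite \'etale Galois cover $Y_0\to X_0$ such that $\sE_z$ becomes trivial on $Y=Y_0\otimes_{\F_q}k$. Let $e$ be the number of components of $Y$.

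The crystalline cohomology of $\sL_n$ on $Y_0$ is locally computed by de~Rham complexes with $R/\fm^n$-flat terms. So it commutes with derived extension of the coefficients. For $n=1$ it is finite dimensional and lies in degrees $0,\dots,2d$. It follows that
\[
\rr\varprojlim_n\rr\Gamma\big((Y_0/W(\F_q))_{\crys},\sL_n\big)
\]
is represented by a complex $P^0\xrightarrow{d^0}P^1\xrightarrow{d^1}\cdots$ of finite free $R$-modules, whose reduction modulo $\fm^n$ computes the cohomology of $\sL_n$; compare \cite[Appendix B]{BO78}. After inverting $p$, its fibre at $z$ computes the cohomology of $\sE_z$ on $Y_0$, and its fibre at $\psi$ computes that of $\sE$ on $Y$.

At $z$ the space $\Hl^0$ has dimension $re$, and $\Hl^1=0$ by Lemma \ref{norm}. So at $z$ the ranks of $d^0$ and $d^1$ add up to the rank of $P^1$. Neither rank can drop when we pass from $z$ to its generisation $\psi$, and their sum cannot exceed the rank of $P^1$. Hence $d^0$ has the same rank at $\psi$ as at $z$. Thus $\Hl^0(Y,\sE)$ has dimension $re$. On each component of $Y$ isocrystals form a Tannakian category, so this forces $\sE$ to be trivial on every component.

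The statement on $\pi_1^{\crys}(X/W,x)$ follows by Galois descent. Indeed, the isocrystals which are trivialised by a given Galois cover are the representations of its Galois group over $K$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{appl}]
Part (a) is a special case of Theorem \ref{main}. For (b), the higher direct images of an isocrystal under $f$ are isocrystals, and they commute with base change \cite[Theorems I and II]{DTZ23}. They have finite monodromy by Theorem \ref{main}. In particular $\rr^if_{\crys*}\sO\otimes K$ becomes trivial on a cover. Its Frobenius is a morphism of isocrystals, so on this cover it is given by a constant matrix. Its fibres $\Hl^i_{\crys}(Z_y/W)\otimes K$ therefore all have the same Newton polygon.
\end{proof}

\end{document}
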